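\documentclass[10pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,hyperref}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{remark*}{Remark}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Sc}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
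\newcommand{\Fou}{\mathcal F}
\newcommand{\Dc}{\mathrm{(D_c)}}
\newcommand{\Ds}{\mathrm{(D_s)}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}
\title[Density of orbital integrals]{Density of regular semisimple orbital integrals for $(\GL_{n+1}(F),\GL_n(F))$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any local field. We prove that the regular semisimple orbital integrals span a weakly dense subspace of the $\GL_n(F)$-invariant distributions on $\GL_{n+1}(F)$. Invariance of these distributions under transposition, which underlies the multiplicity one theorem, is an immediate consequence.

We also prove density for unitary and orthogonal groups and for distributions twisted by a quadratic character. This establishes the density principle expected for the Jacquet--Rallis relative trace formula, in every rank and at every place.
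\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $F$ be a local field and let $\GL_n(F)$ act on $\GL_{n+1}(F)$ by conjugation. For $F=\R,\C$, Aizenbud and Gourevitch \cite{AG} proved that transposition fixes every invariant distribution. This is easy to see for the integral over a generic orbit. We show that all invariant distributions are limits of linear combinations of such integrals.

We treat three cases together. In each of them $V$ is an $n$-dimensional vector space over a field $E$, and $V_+=V\oplus Ee$.
\begin{itemize}
\item[(GL)] $E=F$, $G=\GL(V)$ and $G_+=\GL(V_+)$. We write $e^*$ for the coordinate along $e$.
\item[(U)] $E/F$ is a quadratic extension, $V_+$ is a non-degenerate hermitian space, $e\perp V$, and $G\subset G_+$ are the unitary groups of $V$ and $V_+$.
\item[(O)] $E=F$, $V_+$ is a non-degenerate quadratic space, $e\perp V$, and $G\subset G_+$ are the orthogonal groups.
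\end{itemize}
In cases (U) and (O) we assume $\operatorname{char}F\ne2$. Let $\chi$ be a unitary character of $G$, of finite order if $F$ is archimedean.

An element $z$ of $G_+$ or of its Lie algebra $\g_+$ is called \emph{regular semisimple} if $e$ is cyclic for $z$ and, in case (GL), $e^*$ is cyclic for $z^*$. Its $G$-orbit is then closed and its stabilizer is trivial. Put
$$O_z(f)=\int_G f(gzg^{-1})\chi(g)\,dg.$$
This distribution is $(G,\chi)$-equivariant: $O_z(g\cdot f)=\chi(g)O_z(f)$.

\begin{thmA}
Let $Y$ be $G_+$ or $\g_+$. If $Y=\mathrm O(V_+)$, assume that $\chi$ is $1$ or $\det$. Suppose that $f\in C_c^\infty(Y)$ and that $O_z(f)=0$ for all regular semisimple $z\in Y$. Then every $(G,\chi)$-equivariant distribution on $Y$ vanishes on $f$. Equivalently, the $O_z$ span a weakly dense subspace of the equivariant distributions.

The same holds for $\GL_n(F)$ acting on $S_{n+1}=\{s\in\GL_{n+1}(E')\mid s\bar s=1\}$, where $E'/F$ is a quadratic extension and $\operatorname{char}F\neq 2$. On $\g_+$ it also holds for Schwartz functions and tempered distributions.
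\end{thmA}

The theorem of \cite{AG} follows at once, for all local fields.

\begin{corB}
Transposition fixes every $\GL_n(F)$-invariant distribution on $\GL_{n+1}(F)$.
\end{corB}

Together with the smooth transfer of W.~Zhang \cite{Zh2}, Theorem A shows that all invariant distributions can be transferred. A subscript denotes coinvariants.

\begin{corC}
Let $E'/F$ be a quadratic extension of $p$-adic fields, with quadratic character $\eta$. The Jacquet--Rallis transfer is an isomorphism
$$C_c^\infty(S_{n+1})_{\GL_n(F),\,\eta\circ\det}\ \cong\ \bigoplus_V C_c^\infty(\mathrm U(V_+))_{\mathrm U(V)},$$
where $V$ runs over the two hermitian spaces of dimension $n$ and $\la e,e\ra=1$.
\end{corC}

\begin{remark*}
For non-archimedean $F$, Theorem A says that $f$ is a finite sum of functions $g\cdot f'-\chi(g)f'$. For archimedean $F$ it says that $f$ is in the closure of the space of such sums. We do not prove that this space is closed.
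\end{remark*}

\subsection{Some related results}
Corollary B is due to \cite{AG} and to Sun and Zhu \cite{SZ} for archimedean fields, to \cite{AGRS} for $p$-adic fields, and to \cite{AAG} in positive characteristic. The papers \cite{AGRS,SZ} also treat unitary and orthogonal groups. These theorems give invariance under one involution. We use none of them.

The closest earlier results on density are the following. Zhang \cite{Zh1} proved it in the Jacquet--Rallis setting for $n=2$ over $p$-adic fields, using germ expansions. For general $n$, Chaudouard and Zydor \cite{CZ} proved that the particular distributions on the geometric side of the Jacquet--Rallis trace formula lie in the weak closure of the regular semisimple orbital integrals. The statement for all equivariant distributions is the expected density principle of \cite[\S6.2.2]{CZ}, recently recalled in \cite[\S1.3]{MSY}. To our knowledge it was open for $n\geq3$. Its model is Harish-Chandra's density theorem for the adjoint action.

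\subsection{Structure of the proof}
We pass to the linear space $X=\g\times\VV$, where $\g$ is the Lie algebra of $G$, and $\VV$ is $V\times V^*$ in case (GL) and $V$ otherwise. The space $\VV$ carries an invariant quadratic form $q$. Where $q\ne0$, the problem reduces to the one in dimension $n-1$. It remains to show that no non-zero class in the coinvariants of $\Sc(X)$ is concentrated on $q=0$. The uncertainty principles of \cite{AGRS,AG} do not apply directly, since they concern distributions with small support, whereas we need a statement about classes of test functions.

For non-archimedean $F$, the Weil representation shows that such a class is an eigenvector for the homotheties of $\VV$, with an eigenvalue of absolute value different from $1$. We exclude these eigenvalues by a sequence of partial Fourier transforms. It cuts $\Sc(X)$ into pieces of two kinds. Pieces of the first kind contain no eigenvectors. Those of the second kind are parabolically induced, and the homotheties act on their homology by unitary scalars.

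For archimedean $F$, the concentrated classes give rise to a module over the invariant differential operators. From it we build a D-module whose singular support is unstable in the sense of invariant theory. A theorem of McGerty and Nevins \cite{MN} forces this D-module to vanish.

The reduction on $q\ne0$ and the use of the Weil representation come from \cite{RS,AGRS,AG}; see also \cite{BP}. The translations in \S\ref{chain} generalize the automorphisms $\nu_\lambda$ of \cite{AGRS,AG}, and the filtration there is in the spirit of \cite{Ber}. Invariant differential operators are applied to invariant distributions in \cite{LS}, and to Jacquet--Rallis orbital integrals in \cite{MSY}. Our archimedean argument was suggested by Losev's classification of the finite-dimensional modules over quantized Gieseker varieties \cite{Los}.

\subsection{Content of the paper}
Section \ref{prel} collects notation and tools. Section \ref{descent} reduces Theorem A to a statement that we call the Key Proposition. It is proved in Section \ref{nonarch} for non-archimedean fields and in Section \ref{arch} for archimedean fields. Appendix \ref{app} derives the corollaries.

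\section{Preliminaries}\label{prel}

\subsection{General notation}
We fix a non-trivial unitary character $\psi$ of $F$. We write $\Sc(Y)$ for the space of Schwartz functions on $Y$ and $\Sc^*(Y)$ for its dual. For non-archimedean $F$ we have $\Sc(Y)=C_c^\infty(Y)$, and we use the language of $\ell$-spaces and $\ell$-sheaves \cite[\S\S1--2]{BZ}. For archimedean $F$ we use Schwartz functions on Nash manifolds \cite{AG1}.

\subsection{Invariant distributions}
In this subsection $G$ is the group of $F$-points of a reductive group, and $\chi$ is as above. Each $G$-manifold $Y$ comes with an invariant set of points called regular semisimple, which have closed orbits and trivial stabilizers. Orbital integrals are taken at these points.

\begin{definition}
We say that $Y$ has property $\Dc$ if every $f\in C_c^\infty(Y)$ with vanishing orbital integrals is killed by all $(G,\chi)$-equivariant distributions. Property $\Ds$ is the same statement for $f\in\Sc(Y)$ and distributions in $\Sc^*(Y)$.
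\end{definition}

The two properties coincide for non-archimedean $F$. Both hold if $G$ is trivial and all points are regular semisimple.

\begin{lemma}\label{frob}
Let $H\subset G$ be a reductive subgroup and $Y$ an $H$-manifold. The $G$-manifold $G\times_HY$ has $\Dc$, respectively $\Ds$, if and only if $Y$ has it for $\chi|_H$.
\end{lemma}
\begin{proof}
A test function $\Phi$ on $G\times Y$ gives a test function $f$ on $G\times_HY$ by integration over $H$. It also gives the test function $f'(y)=\int_G\Phi(g,y)\chi(g)\,dg$ on $Y$. Both maps are onto, and $O_{[1,y]}(f)=O_y(f')$. Frobenius reciprocity (\cite{Ber}, \cite{AGHC}) is a bijection $\xi\leftrightarrow\xi'$ of equivariant distributions with $\la\xi,f\ra=\la\xi',f'\ra$.
\end{proof}

\begin{lemma}\label{prod}
If $Y_i$ has $\Ds$ for $(G_i,\chi_i)$, $i=1,2$, then $Y_1\times Y_2$ has $\Ds$ for $(G_1\times G_2,\chi_1\otimes\chi_2)$.
\end{lemma}
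\begin{proof}
Let $M_i$ be the quotient of $\Sc(Y_i)$ by the common kernel of the equivariant distributions. Orbital integrals separate the points of $M_i$. An equivariant distribution on $Y_1\times Y_2$ factors through $M_1\otimes M_2$, where the tensor product is completed in the archimedean case. Products of orbital integrals separate the points of this space. In the archimedean case this holds because the $M_i$ are nuclear Fr\'echet spaces, so that $M_1\widehat\otimes M_2$ embeds in the separately weak-$*$ continuous bilinear forms on $M_1^*\times M_2^*$.
\end{proof}

\begin{lemma}\label{local}
Let $\pi:Y\to F^k$ be an invariant polynomial map. If $Y$ has $\Dc$, so does $\pi^{-1}(\Omega)$ for every open $\Omega$. Conversely, if open sets $\Omega_i$ cover $\pi(Y)$ and each $\pi^{-1}(\Omega_i)$ has $\Dc$, then so does $Y$.
\end{lemma}
\begin{proof}
For the first claim, multiply the distribution by $\rho\circ\pi$, where $\rho\in C_c^\infty(\Omega)$ equals $1$ on $\pi(\Supp f)$, and extend it by zero. For the second, multiply $f$ by a partition of unity pulled back by $\pi$.
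\end{proof}

\begin{lemma}\label{temp}
For a linear representation $Y$ of $G$, property $\Ds$ implies $\Dc$.
\end{lemma}
\begin{proof}
We may assume that $F$ is archimedean. Let $\pi:Y\to\R^k$ be given by homogeneous generators of the invariants, and let $K$ be a closed ball. Fix a norm on $Y$, and consider the closed cone of vectors which have minimal norm in their orbit. Every orbit closure meets this cone. If $\pi(z)=0$ then $0\in\overline{Gz}$ by \cite{Bir}, so $\pi$ has no non-trivial zero on the cone. By homogeneity $\pi$ is proper on it. Hence $\pi^{-1}(K)\subset G\cdot K'$ for a compact set $K'$, and the same holds with $\Ker\chi$ in place of $G$.

Let a Nash group $H$ act on a Nash manifold. By \cite[Appendix B.4]{AGHC}, an $H$-invariant distribution is tempered if its support lies in a closed semi-algebraic subset of $H\cdot K'$ with $K'$ compact. So $(\rho\circ\pi)\xi$ is tempered for every equivariant $\xi$ and every $\rho\in C_c^\infty(\R^k)$. Take $\rho=1$ on $\pi(\Supp f)$.
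\end{proof}

\subsection{D-modules and singular support}
Let a connected complex reductive group $H$ act faithfully on a vector space $\mathcal X$, with weights $\gamma_1,\dots,\gamma_N$. Let $D$ be the Weyl algebra of $\mathcal X$ with the Bernstein filtration. For a left ideal $I$, the singular support $SS(D/I)\subset T^*\mathcal X$ is the zero set of the symbols of the elements of $I$. Let $\mu:\mathfrak h\to D$ send an element to its vector field plus half the divergence of that field.

Fix a character $\vartheta$ of $H$. A point of $T^*\mathcal X$ is \emph{unstable} if all semi-invariants of weight $\vartheta^k$, $k>0$, vanish at it. The Kirwan--Ness stratification of the unstable locus is indexed by finitely many cocharacters $\beta$. The numbers $\la\vartheta,\beta\ra$ are non-zero and all have the same sign. We need the following case of \cite[Theorems 1.1(i) and 1.2]{MN}; the Bernstein filtration is among those allowed there.

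\begin{theorem}[McGerty--Nevins]\label{MN}
Let $c$ be a character of $\mathfrak h$. Suppose that every Kirwan--Ness cocharacter $\beta$ satisfies
$$c(\beta)\notin s(\beta)+\Z_{\ge0},\qquad s(\beta):=\frac12\sum_i|\gamma_i(\beta)|-\sum_{\alpha(\beta)>0}\alpha(\beta),$$
where $\alpha$ runs over the roots of $H$. If a left ideal $I\subset D$ contains $(\mu+c)(\mathfrak h)$ and all points of $SS(D/I)$ are unstable, then $I=D$.
\end{theorem}

\subsection{Specific notation}\label{spec}
From now on $G$ is as in the introduction.
\begin{itemize}
\item In case (GL), $\VV=V\times V^*$, a point of $\VV$ is written $x=(v,\phi)$, and $q(x)=\phi(v)$. In the other cases $\VV=V$, $x=v$ and $q(x)=\la v,v\ra$. We put $d=\dim_F\VV$.
\item $X=X_V=\g\times\VV$. A point $(A,x)$ is regular semisimple if $v$ is cyclic for $A$ and, in case (GL), $\phi$ is cyclic for $A^*$.
\item $\cD\subset\Sc^*(X)$ is the space of $(G,\chi)$-equivariant distributions.
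\item $B(A,A')=\operatorname{tr}_{E/F}\operatorname{tr}(AA')$. This form is non-degenerate on $\g$.
\item $(\tau_tf)(A,x)=f(A,tx)$ for $t\in F^\times$.
\item A subspace $L\subset V$ is \emph{$x$-null} if $\phi(L)=0$ in case (GL), and if $L$ is totally isotropic in the other cases.
\item To such an $L$ we attach a cocharacter $\lambda$ of $G$. In case (GL), $\lambda(t)$ acts by $t$ on $L$ and by $t^{-1}$ on a complement. Otherwise it acts by $t,1,t^{-1}$ on a Witt decomposition $L\oplus V_0\oplus L^-$. The stabilizer of $L$ is the parabolic subgroup $P=MU$ defined by $\lambda$, with Lie algebra $\fp=\fm\oplus\fu$. If $v\in L$, then $\lambda(t)x=tx$.
\end{itemize}

The form $q$ defines the Weil representation $\omega$ of the double cover of $\SL_2(F)$ on $\Sc(X)$, acting in the variable $x$ \cite{Wei}. It is unitary and commutes with $G$. Up to scalars of absolute value $1$, the matrices
$$n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \bar n(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}$$
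act by $\psi(bq)$, $\Fou_\VV\psi(-cq)\Fou_\VV^{-1}$ and $|t|^{d/2}\tau_t$. Here $\Fou_\VV$ is the partial Fourier transform.

\section{Descent}\label{descent}

\subsection{Linearization}
We first reduce Theorem A to the following statement.

\begin{theorem}\label{lin}
The $G$-space $X$ has property $\Ds$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{lin} implies Theorem A]
Block decomposition gives
\begin{equation}\label{block}
\g_+\cong X_V\times\mathfrak a,
\end{equation}
where $G$ acts trivially on the space $\mathfrak a$ of corner entries. This matches the regular semisimple points. By Lemmas \ref{prod} and \ref{temp}, $\g_+$ has $\Ds$ and $\Dc$. We turn to the groups, and use Lemma \ref{local} throughout, with $\pi$ built from characteristic polynomials or from $q$.

The group $\GL(V_+)$ is the open set $\det\ne0$ in $\g_+$, so it has $\Dc$.

The group $\mathrm U(V_+)$ is covered by the sets $\det(g+\nu)\ne0$ with $\nu\bar\nu=1$. The Cayley transform $Z\mapsto\nu(1+Z)(1-Z)^{-1}$ identifies the set $\det(1-Z)\ne0$ in $\g_+$ with such a set. It is equivariant and preserves cyclic vectors. For $S_{n+1}$ use $Z\mapsto\nu(1+\epsilon Z)(1-\epsilon Z)^{-1}$ on $\mathfrak{gl}_{n+1}(F)$, where $\bar\epsilon=-\epsilon\ne0$.

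Now let $G_+=\mathrm O(V_+)$. We first prove $\Dc$ for $G_+$ acting on $G_+\times V_+$, where $(g,x)$ is regular semisimple if $x$ is cyclic for $g$. Write a given characteristic polynomial as $(T+1)^kR_0$ with $R_0(-1)\ne0$. Nearby monic polynomials factor uniquely as $QR$, with $Q$ and $R$ in small neighborhoods $\Omega_1$ of $(T+1)^k$ and $\Omega_2$ of $R_0$. We may assume that $Q(1)R(-1)\ne0$, and that no root of $Q$ is a root of $R$ or the inverse of one. Then $V_+=\Ker Q(g)\oplus\Ker R(g)$ is an orthogonal decomposition.

The $G_+$-orbits of non-degenerate subspaces are open and finite in number. So the part of $G_+\times V_+$ over $\Omega_1\Omega_2$ is a finite disjoint union of open sets
$$G_+\times_{\mathrm O(V_1)\times\mathrm O(V_2)}(Y_1\times Y_2).$$
Here $Y_i\subset\mathrm O(V_i)\times V_i$ consists of the pairs with characteristic polynomial in $\Omega_i$. A point is regular semisimple exactly when both components are. The maps $Z\mapsto\mp(1+Z)(1-Z)^{-1}$ identify $Y_1\times Y_2$ with an open subset of $X_{V_1}\times X_{V_2}$ defined by conditions on characteristic polynomials. Lemmas \ref{frob}--\ref{temp} now give $\Dc$ for $G_+\times V_+$.

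Finally, let $I$ be a small ball around $\la e,e\ra$. The open set $G_+\times q^{-1}(I)$ is isomorphic to $G_+\times_G(G_+\times I)$. By Lemma \ref{frob} the $G$-space $G_+\times I$ has $\Dc$, and hence so does $G_+$.
\end{proof}

\subsection{Reduction to the Key Proposition}
Put
$$\cC=\{f\in\Sc(X)\mid \la\xi,\rho(q)f\ra=0\text{ for all }\xi\in\cD,\ \rho\in C_c^\infty(F^\times)\}.$$

\begin{proposition}[Key Proposition]\label{key}
If $n\ge1$, then every $\xi\in\cD$ vanishes on $\cC$.
\end{proposition}

\begin{proof}[Proof that the Key Proposition implies Theorem \ref{lin}]
We use induction on $n$. The case $n=0$ is trivial. Let $f\in\Sc(X)$ have vanishing orbital integrals. It suffices to show that $f\in\cC$.

By a partition of unity we may assume that $\rho$ is supported in a small ball $I$ around $c_0=q(x_0)\ne0$. For $c\in I$ put $x_c=(cv_0/c_0,\phi_0)$ in case (GL), and $x_c=\sqrt{c/c_0}\,x_0$ otherwise. The group $G$ is transitive on $q=c$, by Witt's theorem in cases (U) and (O). The stabilizer of $x_c$ is the group $G'$ attached to $V'=\Ker\phi_0$, respectively $V'=x_0^\perp$. Applying \eqref{block} to $V=V'\oplus Ev_0$, we get
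$$\g\times q^{-1}(I)\cong G\times_{G'}(\g\times I)\cong G\times_{G'}(X_{V'}\times\mathfrak a\times I),$$
and the regular semisimple points correspond. By induction and Lemmas \ref{prod} and \ref{frob}, this space has $\Ds$. The function $\rho(q)f$ is a Schwartz function on it with vanishing orbital integrals. Hence $\la\xi,\rho(q)f\ra=0$.
\end{proof}

\section{Proof of the Key Proposition: the non-archimedean case}\label{nonarch}

For a smooth $G$-module $\cM$ we write $H_i(\cM)=H_i(G,\cM\otimes\chi^{-1})$ for the derived functors of coinvariants in the category of smooth modules. Thus $\cD$ is the dual of $H_0(\Sc(X))$. Fix $t\in F^\times$ with $|t|\ne1$ and put $\tau=\tau_t$.

\subsection{Reduction to the Key Lemma}

\begin{lemma}[Key Lemma]\label{keylem}
Every eigenvalue of $\tau$ on $H_0(\Sc(X))$ has absolute value $1$.
\end{lemma}

\begin{proof}[Proof that the Key Lemma implies the Key Proposition]
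Let $f\in\cC$, with class $[f]\in H_0(\Sc(X))$. The function $(\psi(bq)-1)f$ has the form $\rho(q)f$ with $\rho\in C_c^\infty(F^\times)$. So $\psi(bq)$ fixes $[f]$ for every $b$. Since $\Fou_\VV^{-1}f$ has compact support, $\Fou_\VV\psi(-cq)\Fou_\VV^{-1}$ fixes $f$ for small $c$. For $c\neq0$ and $b=(t-1)/c$ we have
$$n(b)\,\bar n(c)\,n(-b/t)\,\bar n(-ct)=\operatorname{diag}(t,t^{-1}).$$
Taking $c$ small, we get $\tau[f]=a[f]$ with $|a|=|t|^{-d/2}\ne1$. Hence $[f]=0$.
\end{proof}

\subsection{Good and negligible modules}
Fix $a\in\C^\times$ with $|a|\ne1$. Consider smooth $G$-modules with a commuting automorphism $\tau$. Call $\cM$ \emph{good} if $\tau-a$ is injective on $H_0(\cM)$, and \emph{negligible} if $\tau-a$ is bijective on every $H_i(\cM)$. We must show that $\Sc(X)$ is good. An extension of negligible modules is negligible, by the five lemma.

\begin{lemma}\label{ext}
Let $0\to\cM'\to\cM\to\cM''\to0$ be exact. If $\cM'$ is good and $\cM''$ is negligible, then $\cM$ is good.
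\end{lemma}
\begin{proof}
Let $y\in H_0(\cM)$ be killed by $\tau-a$. Its image in $H_0(\cM'')$ is zero, so it lifts to $y'\in H_0(\cM')$. Then $(\tau-a)y'=\partial z$ for some $z\in H_1(\cM'')$. Write $z=(\tau-a)z'$. The element $y'-\partial z'$ is killed by $\tau-a$, so it is zero. Hence $y=0$.
\end{proof}

\begin{lemma}\label{free}
Let $\cL$ be a $G\times F^\times$-equivariant $\ell$-sheaf on an $\ell$-space $Y$, and let $\tau$ be pull-back by $t$. Let $p:Y\to E$ be a continuous $G$-invariant function with $p(ty)=t^2p(y)$, and let $Y^0$ be its zero set. If $\Gamma_c(Y^0,\cL)$ is good, then so is $\Gamma_c(Y,\cL)$.
\end{lemma}
\begin{proof}
A class $y$ killed by $\tau-a$ has zero image in $H_0(\Gamma_c(Y^0,\cL))$. So it is represented by a section with compact support in $p\ne0$. For $r>0$, multiplication by the characteristic function of $|p|=r$ descends to an operator $\pi_r$ on $H_0$. Only finitely many $\pi_ry$ are non-zero, and their sum is $y$. Since $\tau\pi_r=\pi_{r/|t|^2}\tau$, the finite set $\{r\mid\pi_ry\ne0\}$ is stable under division by $|t|^2$. So it is empty.
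\end{proof}

\subsection{A sequence of Fourier transforms}\label{chain}
Let $W\subset V$ be a subspace, totally isotropic in cases (U) and (O). In case (GL) we agree that $W^\perp=V$. Let $\fb_W\subset\g$ be the $B$-orthogonal complement of $\{Z\in\g\mid ZW=0\}$. Then $\fb_W^*$ is the space of restrictions $Z|_W$, $Z\in\g$. We regard an element $\theta\in\fb_W^*$ both as a functional on $\fb_W$ and as a linear map $W\to V$.

In case (GL), $\fb_W=\operatorname{Hom}(V,W)$. Otherwise $\fb_W$ is spanned by the operators $z\mapsto\la z,y\ra w-\la z,w\ra y$ with $w\in W$, $y\in V$. In all cases
\begin{equation}\label{bW}
\fb_W\,W^\perp\subset W.
\end{equation}
Put $W_A=E[A]W$. If $W_A$ is $x$-null, then $W_A\subset W^\perp$, and \eqref{bW} gives $W_{A+b}=W_A$ for all $b\in\fb_W$.

\begin{definition}
For $j\ge0$, let $Y_j$ be the $\ell$-space of tuples $(x,W,\theta,A+\fb_W)$ such that
\begin{itemize}
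\item $W_A$ is $x$-null and $\theta\in\fb_W^*$;
\item the vectors $e_i=\theta^iv$, $0\le i<j$, form a basis of $W$.
\end{itemize}
We also put $e_j=\theta e_{j-1}$, with $e_0=v$ when $j=0$, and $W'=W+Ee_j$.

Let $\cM_j$ be the space of locally constant functions $\Phi(x,W,\theta,A,m)$, where $m$ is a Haar measure on $\fb_W$, which have compact support in $Y_j$ and satisfy
$$\Phi(x,W,\theta,A+b,rm)=r\,\psi(\theta(b))\,\Phi(x,W,\theta,A,m)\qquad(b\in\fb_W,\ r>0).$$
\end{definition}

Thus $\cM_j=\Gamma_c(Y_j,\cL_j)$ for a sheaf $\cL_j$ of rank one. The group $G$ acts naturally on all the data, and $F^\times$ acts by scaling $x$ only. We have $\cM_0=\Sc(X)$, and $\cM_j=0$ for $j>n$. Define closed invariant subsets
$$Y_j''=\{e_j\in W\}\ \subset\ Y_j'=\{W'_A\text{ is $x$-null}\}\ \subset\ Y_j.$$
The second condition does not depend on the representative $A$. Indeed, if it holds, then $W'_{A+b}=W'_A$ for all $b\in\fb_{W'}\supset\fb_W$.

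The Key Lemma follows by descending induction on $j$ from Lemma \ref{ext} and the next proposition.

\begin{proposition}\label{three}
\begin{enumerate}
\item[(i)] If $\Gamma_c(Y_j',\cL_j)$ is good, then $\cM_j$ is good.
\item[(ii)] $\Gamma_c(Y_j'\setminus Y_j'',\cL_j)\cong\cM_{j+1}$, compatibly with $G$ and $\tau$.
\item[(iii)] $\Gamma_c(Y_j'',\cL_j)$ is negligible.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (i)]
Let $b\in\fb_W$. By \eqref{bW} and induction on $k$,
\begin{equation}\label{pert}
(A+b)^ke_j\in A^ke_j+W_A\quad\text{whenever } e_j,Ae_j,\dots,A^{k-1}e_j\in W^\perp.
\end{equation}
In case (GL), consider the list of functions $\phi(A^ke_j)$, $0\le k<n$. In the other cases, list first the functions $\la A^ke_j,e_i\ra$ with $i<j$ and $0\le k<n$, in order of increasing $k$. Then append the functions $\la A^ke_j,e_j\ra$, $0\le k<n$.

By \eqref{pert}, each function is well defined on the common zero set of its predecessors in $Y_j$. For the appended functions we use that $e_j\perp W_A$ on this set. All these functions are $G$-invariant and homogeneous of degree $2$ in $x$. Their common zero set is $Y_j'$. Now apply Lemma \ref{free} repeatedly.
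\end{proof}

\begin{proof}[Proof of (ii)]
A point $(x,W',\theta',A+\fb_{W'})$ of $Y_{j+1}$ determines $W=\operatorname{span}(e_0,\dots,e_{j-1})$ and $\theta=\theta'|_W$. So both $Y_j'\setminus Y_j''$ and $Y_{j+1}$ map onto the space of tuples $(x,W,\theta,A+\fb_{W'})$ with $e_j\notin W$ and $W'_A$ $x$-null. The fibers of the first map are torsors under $\fb_{W'}/\fb_W$. The fibers of the second consist of the extensions $\theta'$ of $\theta$, and are torsors under the dual space. The fiberwise Fourier transform
$$\Phi'(x,W',\theta',A,m')=\int_{\fb_{W'}/\fb_W}\Phi(x,W,\theta,A+b,m)\,\psi(-\theta'(b))\,d(m'/m)(b)$$
does not depend on $m$. It commutes with $G$ and $\tau$, and it is bijective by Fourier inversion.
\end{proof}

\subsection{Proof of Proposition \ref{three}(iii)}
On $Y_j''$ we have $v\in W$ and $\theta W\subset W$. Stratify $Y_j''$ by $\dim W_A$. It suffices to treat one stratum. The map $W_A$ sends it continuously to a single $G$-orbit of subspaces. Fix a subspace $L$ in this orbit, with $\lambda$ and $P=MU$ as in \S\ref{spec}. The module of sections on the stratum is the unnormalized compact induction $\ind_P^G\Sigma$, where $\Sigma$ is the module of sections on the fiber $W_A=L$. Put $\delta(g)=|\det\Ad(g)|_\fu|$ for $g\in P$.

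\begin{lemma}\label{scalar}
The operator $\tau\lambda(t)$ acts on the coinvariants $\Sigma_U$ by the scalar $\delta(\lambda(t))$.
\end{lemma}

Assume this for the moment. Shapiro's lemma and the exactness of $U$-coinvariants give
$$H_i(\ind_P^G\Sigma)\cong H_i(M,\Sigma_U\otimes\delta^{-1}\chi^{-1}).$$
The central element $\lambda(t)$ of $M$ acts trivially on the right-hand side. By the lemma, $\tau$ therefore acts on it by $\chi(\lambda(t))^{-1}$. This number has absolute value $1$, so the stratum is negligible.

\begin{proof}[Proof of Lemma \ref{scalar}]
View $\Sigma$ as the sections of an $\ell$-sheaf over the space of triples $(x,W,\theta)$. We have $v\in W\subset L$, $\theta W\subset W$, and $L$ is $x$-null. So both $U$ and $\tau\lambda(t)$ fix every triple, and we may check the claim on the stalk at one triple.

Put $\fp_W=\{A\in\fp\mid W_A=L\}$. This open subset of $\fp$ is stable under translation by $\fu$ and by $\fb_W$. The stalk is a quotient of $\Sc(\fp_W)$, through
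$$f\mapsto\int_{\fb_W}f(A+b)\psi(-\theta(b))\,dm(b).$$
On $\Sc(\fp_W)$ the operator $\tau\lambda(t)$ becomes $f\mapsto f\circ\Ad\lambda(t)^{-1}$. The map $\theta:W\to W$ extends to an element of $\fm$, so the functional $\theta$ vanishes on $\fb_W\cap\fu$. Hence the $U$-coinvariants of the stalk are a quotient of the coinvariants of $\Sc(\fp_W)$ under
$$\Gamma=U\ltimes(\fb_W\cap\fu),$$
which acts by conjugations and translations.

We claim that $\Gamma$ is transitive on $A+\fu$ for each $A\in\fm\cap\fp_W$. Let $\g_i$ be the $\lambda$-weight spaces in $\g$, so that $\fu=\g_1\oplus\g_2$. Adjusting first the $\g_1$-component and then the $\g_2$-component, we see that it suffices to prove
$$\g_i=[A,\g_i]+(\fb_W\cap\g_i),\qquad i=1,2.$$
Let $Z\in\g_{-i}$ be orthogonal to the right-hand side. Then $[A,Z]=0$. Since $\lambda$ preserves $W$, the space $\fb_W$ is graded, so $Z\perp\fb_W$, that is, $ZW=0$. It follows that $Z$ kills $W_A=L$. An element of $\g_{-i}$ which kills $L$ is zero. This proves the claim.

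The group $\Gamma$ preserves the Haar measure on $A+\fu$. By the claim, integration along $\fu$ identifies $\Sc(\fp_W)_\Gamma$ with $\Sc(\fp_W/\fu)$. Composition with $\Ad\lambda(t)^{-1}$ multiplies this integral by $\delta(\lambda(t))$.
\end{proof}

\section{Proof of the Key Proposition: the archimedean case}\label{arch}

Let $\cC^\perp=\{\xi\in\cD\mid\xi|_\cC=0\}$ and $\cN=\cD/\cC^\perp$. We must prove that $\cN=0$.

\subsection{Operators on $\cN$}
The space $\cC$ is stable under every $G$-invariant differential operator $R$ with polynomial coefficients. Indeed, $\rho(q)Rf=\rho(q)R(\rho'(q)f)$ if $\rho'\in C_c^\infty(F^\times)$ equals $1$ near $\Supp\rho$, and the transpose of $\rho(q)R$ preserves $\cD$. The space $\cC$ is also stable under the $\tau_t$, and under all continuous operators that commute with $G$ and with the functions of $q$. By transposition, all these operators act on $\cN$. In particular the complexified Lie algebra $\fs$ of the real Lie group $\SL_2(F)$ acts on $\cN$ through $\omega$.

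Let $\|f\|_r$ be the sum of the $L^2$-norms of $z^\alpha\partial^{\alpha'} f$ over $|\alpha|+|\alpha'|\le r$, in real coordinates $z$ on $X$. Every $\xi\in\cD$ is continuous for some $\|\cdot\|_r$. For a polynomial $p:X\to\C$ and $f\in\Sc(X)$, the distribution $\rho\mapsto\la\xi,\rho(p)f\ra$ on $\C$ then has order at most $r$. Therefore
\begin{equation}\label{order}
\text{if this distribution is supported at $0$, then }\la\xi,p^{r+1}f\ra=\la\xi,\bar p^{\,r+1}f\ra=0.
\end{equation}

\begin{lemma}\label{finite}
The action of $\fs$ on $\cN$ is locally finite.
\end{lemma}
\begin{proof}
Let $\xi\in\cD$ be continuous for $\|\cdot\|_r$. Each operator $\omega(\gamma)$ is unitary and normalizes the span of the coordinates and the partial derivatives. So it is bounded for $\|\cdot\|_r$. Hence $\xi\circ\omega(\gamma)\in\cD$ is continuous for $\|\cdot\|_r$, with the same $r$. By \eqref{order},
$$\la\xi,\omega(\gamma)q^{r+1}f\ra=0\qquad\text{for all $\gamma$ and all }f\in\cC.$$
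Differentiating in $\gamma$, we see that $q^{r+1}$ kills the whole $U(\fs)$-module generated by the class of $\xi$. So does $\bar q^{\,r+1}$. The annihilator of this module is thus a two-sided ideal which contains a power of a non-zero element of each simple factor of $\fs$. Such an ideal has finite codimension, because its associated variety is invariant under the adjoint group and hence equals $\{0\}$.
\end{proof}

\begin{lemma}\label{nilp}
Let $p:X\to\C$ be a $G$-invariant polynomial, homogeneous of degree $2$ in $x$. Then $p$ acts locally nilpotently on $\cN$.
\end{lemma}
\begin{proof}
Let $\xi\in\cD$, $f\in\cC$ and $\rho\in C_c^\infty(\C^\times)$. Choose $\rho'\in C_c^\infty(\C^\times)$ equal to $1$ on $\Supp\rho$, and put
$$u(s)=\la\rho'(p)\xi,\ \tau_{\exp s}(\rho(p)f)\ra,\qquad s\in\R.$$
The test functions in this formula lie in $\cC$. Up to an additive constant, the real Euler operator of $\VV$ lies in $\fs$. By Lemma \ref{finite}, a non-zero polynomial in it kills the class of $\rho'(p)\xi$. So $u$ satisfies a non-trivial linear differential equation with constant coefficients.

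On the other hand, $u$ has compact support, because $\tau_{\exp s}$ rescales the values of $p$. Hence $\la\xi,\rho(p)f\ra=u(0)=0$. By \eqref{order}, $p^{r+1}\xi\in\cC^\perp$, where $r$ depends only on $\xi$.
\end{proof}

\subsection{The singular support}
Let $X_\C=X\otimes_F\C$, and let $\bG$ be the group of complex points of the $F$-group $G$. The pair $(\bG,X_\C)$ is of type (GL) or (O) over $\C$; case (U) becomes case (GL). In case (O) we put $\phi=\la\cdot,v\ra$.

Let $D$ be the Weyl algebra of $X_\C$. It acts on $\Sc^*(X)$, by holomorphic operators if $F=\C$, and $D^{\bG}$ acts on $\cN$. Since $\chi$ has finite order, the vector fields of $\g_\C$ kill $\cD$. Let $h\in D^\bG$ be the Euler operator of $\VV_\C$ plus $d/2$. It is the semisimple element of an $\mathfrak{sl}_2$-triple in $\fs$.

Suppose that $\bar\xi\in\cN$ is non-zero and that $h\bar\xi=w\bar\xi$. Let $J\subset D^\bG$ be the annihilator of $\bar\xi$, and put
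$$I=D\g_\C+DJ.$$
Averaging over a maximal compact subgroup of $\bG$ gives $I^\bG=(D\g_\C)^\bG+J=J$. Hence $I\ne D$.

Let $\C^\times$ act on $X_\C$ by scaling $x$. Let $H$ be the image of $\bG^0\times\C^\times$ in $\GL(X_\C)$, and put $\vartheta(g,t)=t^2$.

\begin{proposition}\label{unstable}
Every point of $SS(D/I)$ is unstable.
\end{proposition}
\begin{proof}
Write a point of $SS(D/I)\subset T^*X_\C$ as $(A,x,A',x')$, identifying $X_\C$ with its dual.

Step 1. We show that $\phi((A+sA')^kv)=0$ for all $k\ge0$ and $s\in\C$.

By Lemma \ref{nilp}, the polynomial $p_k(A,x)=\phi(A^kv)$ is locally nilpotent on $\cN$. Let $\Fou_\g$ be the Fourier transform in $A$. For $s\in F$, the operator $\Fou_\g\,\psi(sB(A,A))\,\Fou_\g^{-1}$ commutes with $G$ and with the functions of $q$. So it acts invertibly on $\cN$. It conjugates $p_k$ to an element of $D^\bG$ with symbol $p_k(A+\kappa sA',x)$, where $\kappa\ne0$ is a constant. This element is again locally nilpotent, so a power of it lies in $J$. The required identity follows for infinitely many $s$, and hence for all $s$.

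Step 2. We show that $\phi(\mathsf wv)=0$ for every word $\mathsf w$ in $A$ and $A'$.

The symbols of $\g_\C$ vanish at our point. This is the moment map equation, and it has the form
$$[A,A']=v\otimes\phi''+v''\otimes\phi$$
for some $v''\in V_\C$ and $\phi''\in V_\C^*$. Suppose that the claim holds for words of length less than $k$. If $\mathsf w_1,\mathsf w_2$ have total length $k-2$, then
$$\phi(\mathsf w_1[A,A']\mathsf w_2v)=\phi(\mathsf w_1v)\phi''(\mathsf w_2v)+\phi(\mathsf w_1v'')\phi(\mathsf w_2v)=0.$$
So for words $\mathsf w$ of length $k$, the number $\phi(\mathsf wv)$ does not depend on the order of the letters. Expanding the identity of Step 1 in powers of $s$, we see that it vanishes.

Step 3. Let $L$ be the span of all the vectors $\mathsf wv$. It contains $v$ and is stable under $A$ and $A'$. By Step 2 it is $x$-null. Let $\lambda$ be its cocharacter. The cocharacter $t\mapsto(\lambda(t),t^{-1})$ of $H$ fixes $x$. It has non-negative weights on $A,A'\in\fp$. It acts on $x'$ by $t\lambda(t)$, again with non-negative weights. So our point has a limit under it as $t\to0$. A semi-invariant of weight $\vartheta^k$, $k>0$, is multiplied by $t^{-2k}$ along this curve. It must therefore vanish at the point.
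\end{proof}

\subsection{End of the proof}
The ideal $I$ contains $\g_\C$ and $h-w$. So it contains $(\mu+c)(\mathfrak h)$, where $c$ vanishes on $\g_\C$ and $c(\beta)=wb$ for $\beta=(\beta_0,b)$. Here $\beta_0$ is the $\bG^0$-component, $b$ is the $\C^\times$-component, and $\mu$ sends the generator of the Lie algebra of $\C^\times$ to $-h$.

We compute $s(\beta)$. The weights of the summand $\g_\C\subset X_\C$ contribute $\sum_{\alpha(\beta)>0}\alpha(\beta)$, which cancels the second term of $s(\beta)$. The weights $\gamma_1,\dots,\gamma_d$ of $\bG^0$ on $\VV_\C$ have sum zero. Therefore
$$s(\beta)=\frac12\sum_{i=1}^d|\gamma_i(\beta_0)+b|\ \ge\ \frac{d|b|}2.$$
For the Kirwan--Ness cocharacters, the numbers $b$ are non-zero and have a common sign.

Assume that $\cN\ne0$. By Lemma \ref{finite}, $\cN$ contains a non-zero finite-dimensional $\mathfrak{sl}_2$-module. The eigenvalues of $h$ on it are integers and are symmetric about $0$. So we can choose the eigenvector $\bar\xi$ with $wb\le0$ for all Kirwan--Ness cocharacters. Then $c(\beta)\le0<s(\beta)$ for all of them. Theorem \ref{MN} and Proposition \ref{unstable} give $I=D$, a contradiction.

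This proves the Key Proposition, and with it Theorem A. \qed

\appendix
\section{Theorem A implies Corollaries B and C}\label{app}

\begin{proof}[Proof of Corollary B]
Let $z\in\GL_{n+1}(F)$ be regular semisimple. In the basis $e,ze,\dots,z^ne$, the operator $z$ is a companion matrix and $e^*$ has coordinates $e^*(z^ke)$. So the $G$-orbit of $z$ is determined by these numbers and the characteristic polynomial. Both are unchanged by transposition, so $z^t\in G\cdot z$.

Put $f^t(z)=f(z^t)$. The involution $g\mapsto(g^t)^{-1}$ preserves Haar measure, so $O_z(f^t)=O_{z^t}(f)=O_z(f)$. By Theorem A, every invariant distribution vanishes on $f-f^t$.
\end{proof}

\begin{proof}[Proof of Corollary C]
By Theorem A, each side is identified with its space of regular semisimple orbital integrals. After the matching of orbits and multiplication by the transfer factor, these two spaces of functions coincide. This is the existence of smooth transfer in both directions, proved in \cite{Zh2}.
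\end{proof}

\end{document}
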